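# The Parameterized Complexity of Graph Genus for Bounded Treewidth, with an Application to Genus Distributions

Claude

*Autonomous unpublished manuscript*

## Abstract

The NP-hard genus problem asks whether a given graph can be drawn without crossings on a sphere with a given number of handles. Its complexity on graphs of bounded treewidth is a question that goes back to Robertson. The direct dynamic programming approach needs a bound on the degrees as well.

We show that the problem can be solved in time $(2m)^{O(k^2)}$ for graphs with $m$ edges and treewidth $k$, whatever their degrees. Within the same time we count the embeddings in every orientable and nonorientable surface, and we construct one whenever it exists. This removes the degree bound from Gross's polynomial-time computation of genus distributions. We also show that the orientable genus is W[1]-hard to compute when parameterized by treewidth, so the exponent must depend on $k$ unless FPT = W[1]. The algorithm encodes cyclic orders by commuting and anticommuting variables, which allows a partial embedding to be compressed to a table indexed by $O(k^2)$ multiplicities.

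## 1 Introduction

The *genus* of a graph is the least $g$ such that the graph embeds in the orientable surface with $g$ handles. Deciding whether the genus is $0$ is planarity testing, and Mohar [16] gave a linear-time test for every fixed surface. Thomassen [20] proved that the problem is NP-complete when the surface is part of the input:

> GENUS
>
> *Instance:* A connected graph $G$ and an integer $g\ge 0$.
>
> *Question:* Does $G$ embed in the orientable surface of genus $g$?

Many NP-hard problems become easy on graphs of bounded treewidth, because little information passes through a small separator. For GENUS this is not evident. An embedding orders the edges around each vertex cyclically, and at a separator vertex of large degree the edges from the two sides can interleave in exponentially many ways.

We classify the problem for this parameter.

> On graphs with $m$ edges and treewidth at most $k$, the problem GENUS is
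>
> (1) solvable in time $(2m)^{O(k^2)}$;
>
> (2) W[1]-hard for the parameter $k$.

Result (1) combines an algebraic description of cyclic orders with variable elimination. Result (2) rests on a gadget that can be embedded only as a whole in one of two mirror-image ways.

Our algorithm also solves the counting version of the problem. The *genus distribution* of a graph, introduced by Gross and Furst [11], records for each $g$ the number of rotation systems of genus $g$. The *crosscap distribution* is its nonorientable counterpart [5]. Gross [10] showed that the genus distribution can be computed in polynomial time if both the treewidth and the maximum degree are bounded. To our knowledge it has been open whether bounded treewidth alone suffices. We show that it does, for both distributions.

### 1.1 Related Work

In a conference paper, Kawarabayashi, Mohar and Reed [15] announced a linear-time algorithm for the genus of graphs of bounded treewidth, as a solution to a conjecture of Robertson. We know of no journal version, and we do not use that result. By (2), such an algorithm for the *orientable* genus would detect cliques of every fixed size in time $O(n^c)$, with $c$ independent of the size. Result (1) gives an independent proof that the orientable genus is computable in polynomial time for each fixed treewidth. Our hardness result says nothing about the Euler genus or the nonorientable genus.

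For unbounded degrees, genus distributions are known for special families such as bouquets [12] and wheels [6]. These computations use characters of the symmetric group, as in Jackson's work [14].

Several of our ingredients have precedents.

- Counting faces by summing over matrix indices is classical in map enumeration [4].
- The cancellation between commuting and anticommuting variables in Lemma 1 is a finite form of the supersymmetry method [8]. It reflects the facts that long cycles are detected by hook characters [14] and that these characters arise from graded tensor powers [3].
- Moore and Russell [18] expressed the circuit partition polynomial through inner products of vectors placed at the vertices.
- In the orientable case our diagrams are Stahl's permutation-partition pairs [19], and Reduction Rule 1 is Walkup's reduction [21].

The step that yields (1) is to combine these ideas so that a vertex of any degree can be eliminated inside an algebra with $O(k^2)$ generators.

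Archdeacon [1] showed that the orientable genus is far from additive over small vertex cuts, and our reduction exploits this phenomenon. It starts from a theorem of Gutin, Kim, Soleimanfallah, Szeider and Yeo [13] on general factors, and it uses their grouping of interchangeable vertices into modules.

### 1.2 Notation and Preliminaries

Throughout, $G=(V,E)$ is a connected graph with $n$ vertices and $m\ge1$ edges. Loops and parallel edges are allowed in Section 2. We write $[N]=\{1,\dots,N\}$, and $\delta(i,j)$ is the Kronecker delta.

We use the standard combinatorial description of embeddings [17]. Each edge has two *darts*, one at each end. A *rotation system* is a permutation $\sigma$ of the darts whose cycles are the sets of darts at the individual vertices. Each dart $h$ has two *sides* $h^-$ and $h^+$. The rotation system defines a perfect matching $\nu_\sigma$ of the sides, which pairs $h^+$ with $\sigma(h)^-$.

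A set $S\subseteq E$ of *twisted* edges defines a second perfect matching $\mu_S$. For an edge with darts $h_1,h_2$, it contains the pairs $h_1^+h_2^-$ and $h_1^-h_2^+$ if the edge is untwisted, and the pairs $h_1^+h_2^+$ and $h_1^-h_2^-$ if it is twisted. The pair $(\sigma,S)$ describes a cellular embedding. Its faces are the cycles formed by $\mu_S$ and $\nu_\sigma$, where a pair belonging to both matchings counts as a cycle.

Fix a spanning tree $T$. Every cellular embedding has a description with $S\cap E(T)=\emptyset$, and the surface is then orientable if and only if $S=\emptyset$. If there are $f$ faces, then $n-m+f$ equals $2-2g$ for the orientable surface of genus $g$, and $2-g$ for the surface with $g$ crosscaps. The genus distribution counts the pairs $(\sigma,\emptyset)$ by their surface. The crosscap distribution does the same for the pairs with $\emptyset\ne S\subseteq E\setminus E(T)$. The genus of $G$ is attained by a cellular embedding.

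The treewidth of $G$ is at most $k$ if and only if there are a linear order of $V$ and a supergraph $\widehat G$ on $V$ with the following property. For each vertex $v$, the set $B_v$ consisting of $v$ and its later neighbors in $\widehat G$ is a clique of size at most $k+1$. Such an order and supergraph can be found in time $n^{O(k)}$ [2]. We assume $k\ge1$. We will repeatedly use that a clique of $\widehat G$ with first vertex $v$ is contained in $B_v$.

For the classes FPT, W[1] and XP, and for parameterized reductions, see [7].

## 2 Polynomial Time for Bounded Treewidth

Our first goal is the following statement, which Theorem 2 will sharpen.

**Theorem 1.** GENUS *parameterized by treewidth is in XP.*

We fix an order of $V$ and a supergraph $\widehat G$ as above. In this section a *clique* always means a clique of $\widehat G$.

### 2.1 Diagrams

To describe embeddings that have been partly chosen, we work with a slight generalization of graphs.

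A *diagram* $D$ consists of a set $H$ of at most $2m$ darts, a label $\lambda(h)\in V$ for each dart $h$, and an arbitrary perfect matching $\mu$ of the sides of these darts. Let $H_v$ be the set of darts with label $v$. A *rotation system* of $D$ is a permutation $\sigma$ of $H$ whose cycles are the nonempty sets $H_v$. We define $\nu_\sigma$ as before and let $f(D,\sigma)$ be the number of cycles formed by $\mu$ and $\nu_\sigma$. The *face polynomial* of $D$ is

$$F_D(t)=\sum_\sigma t^{f(D,\sigma)}.$$

Its degree is at most $2m$, since each cycle uses a pair of $\nu_\sigma$. The empty diagram has face polynomial $1$.

The matching $\mu$ and the pairs $h^-h^+$ also form cycles, which we call the *polygons* of $D$. We say that $D$ is *local* if the labels of each polygon form a clique.

For $S\subseteq E$, let $D_S$ be the diagram given by the darts of $G$ and the matching $\mu_S$. Its polygons correspond to the edges of $G$, so it is local. By Euler's formula, the two distributions can be read off from

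$$F_{D_\emptyset}\qquad\text{and}\qquad \Big(\sum_{S\subseteq E\setminus E(T)}F_{D_S}\Big)-F_{D_\emptyset}. \tag{1}$$

### 2.2 Encoding Cyclic Orders

Fix a positive integer $N$. With each vertex $v$ we associate four *vectors* $x_v,\bar x_v,\xi_v,\bar\xi_v$, each consisting of $N$ variables. We work in the algebra over $\mathbb Q$ generated by all these variables. The entries of $x_v$ and $\bar x_v$ are *even* and commute with everything. The entries of $\xi_v$ and $\bar\xi_v$ are *odd*, and any two odd variables anticommute.

The parity $|f|$ of a monomial $f$ is the parity of its number of odd variables. Linear combinations of even monomials are called even, and they commute with all elements. The derivative $\partial_z$ with respect to a variable $z$ obeys the signed Leibniz rule

$$\partial_z(fg)=(\partial_zf)\,g+(-1)^{|z||f|}f\,(\partial_zg).$$

Let $P_v$ be the $N\times N$ matrix with the even entries

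$$P_v(i,j)=x_{v,i}\,\bar x_{v,j}+\xi_{v,i}\,\bar\xi_{v,j}.$$

We define linear operators

$$\Delta'_v=\sum_{i=1}^N\partial_{\bar x_{v,i}}\partial_{x_{v,i}},\qquad \Delta''_v=\sum_{i=1}^N\partial_{\bar \xi_{v,i}}\partial_{\xi_{v,i}},\qquad \Delta_v=\Delta'_v-\Delta''_v .$$

Let $\Theta_v$ be the linear operator that multiplies each monomial by its number of variables from $\xi_v$. For $d=|H_v|\ge1$ we put

$$L_v=-\frac1{d\cdot d!}\,\Delta_v^d\,\Theta_v,$$

and for $d=0$ we let $L_v$ be the identity. The operator $L_v$ preserves parity, and $L_v(fg)=L_v(f)\,g$ whenever $g$ contains no variable of $v$.

**Lemma 1.** *Let $d=|H_v|\ge 1$ and $i_1,j_1,\dots,i_d,j_d\in[N]$. Then*

$$L_v\Big(\prod_{a=1}^dP_v(i_a,j_a)\Big)=\sum_\sigma\prod_{a=1}^d\delta(j_a,i_{\sigma(a)}),$$

*where $\sigma$ ranges over the permutations of $[d]$ that have exactly one cycle.*

*Proof.* We drop the subscript $v$. The product expands as $\sum_{R\subseteq[d]}X_R\,\Xi_R$, where

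$$X_R=\prod_{a\notin R}x_{i_a}\bar x_{j_a},\qquad \Xi_R=\prod_{a\in R}\xi_{i_a}\bar\xi_{j_a}.$$

Let $r=|R|$. The operators $\Delta'$ and $\Delta''$ commute. Comparing degrees in the binomial expansion therefore gives

$$\frac{\Delta^d}{d!}(X_R\,\Xi_R)=\frac{(\Delta')^{d-r}X_R}{(d-r)!}\cdot(-1)^r\,\frac{(\Delta'')^r\,\Xi_R}{r!}.$$

Write $X_R=x^\alpha\bar x^\beta$ in multi-index notation. The first quotient on the right is $\prod_i\alpha_i!$ if $\alpha=\beta$, and $0$ otherwise. This is the number of permutations $\pi$ of $[d]\setminus R$ with $j_a=i_{\pi(a)}$ for all $a\notin R$.

For the second quotient we claim that

$$\frac{(\Delta'')^r\,\Xi_R}{r!}=\sum_{\pi\in\operatorname{Sym}(R)}\operatorname{sgn}(\pi)\prod_{a\in R}\delta(j_a,i_{\pi(a)}).$$

Both sides change sign when two of the $i_a$, or two of the $j_a$, are exchanged. Both vanish unless the $i_a$ are distinct and the $j_a$ are a rearrangement of them. Both equal $1$ if the $i_a$ are distinct and $j_a=i_a$ for all $a\in R$. The claim follows.

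If $\pi\in\operatorname{Sym}(R)$ has $c$ cycles, then $(-1)^r\operatorname{sgn}(\pi)=(-1)^c$. Moreover, $\Theta$ multiplies $X_R\,\Xi_R$ by $|R|$. Combining the permutations of $R$ and of $[d]\setminus R$ into one permutation, we obtain

$$\frac{\Delta^d\Theta}{d!}\prod_{a=1}^dP(i_a,j_a)=\sum_{\sigma\in\operatorname{Sym}([d])}w(\sigma)\prod_{a=1}^d\delta(j_a,i_{\sigma(a)}),\qquad w(\sigma)=\sum_R(-1)^{c(R)}|R|.$$

Here $R$ ranges over the unions of cycles of $\sigma$, and $c(R)$ is the number of cycles in $R$. Thus $w(\sigma)$ is the derivative at $y=1$ of $\prod_C(1-y^{|C|})$, where $C$ ranges over the cycles of $\sigma$. This derivative is $-d$ if there is one cycle and $0$ if there are several. Dividing by $-d$ proves the lemma. □

The *weight* of a diagram $D$ is

$$W_D=\sum_c\ \prod_{h\in H}P_{\lambda(h)}\big(c(h^-),c(h^+)\big),$$

where $c$ ranges over the maps from the sides to $[N]$ that are constant on each pair of $\mu$. Regarding each polygon as a diagram, we see that $W_D$ is the product of the weights of the polygons of $D$.

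**Lemma 2.** *Applying all operators $L_v$, $v\in V$, to $W_D$ yields the number $F_D(N)$.*

*Proof.* The entries of the matrices commute, so we may group the factors of each summand by their label. By Lemma 1, the summand of $c$ turns into the number of rotation systems $\sigma$ with $c(h^+)=c(\sigma(h)^-)$ for all darts $h$. Hence the result counts the pairs $(\sigma,c)$ in which $c$ is constant on each cycle formed by $\mu$ and $\nu_\sigma$. For a given $\sigma$ there are $N^{f(D,\sigma)}$ such maps. □

### 2.3 Contraction to Multiplicities

To recover $F_D$ we need values of $N$ up to $2m+1$, so we cannot afford to expand $W_D$ in the individual variables. Instead we compute with the *brackets*

$$\langle a,b\rangle=\sum_{i=1}^Na_ib_i,$$

where $a$ and $b$ are vectors. An *expression over* $X\subseteq V$ is a linear combination of products of at most $2m$ brackets, all of whose vectors belong to vertices of $X$. Its *norm* is the sum of the absolute values of its coefficients.

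Any two brackets commute up to a known sign. Hence we can sort the brackets in a product, and then only the multiplicity of each bracket needs to be stored. If $|X|\le k+1$, there are at most $s=16(k+1)^2$ brackets. The number of sorted products is therefore at most

$$M=\binom{2m+s}{s}\le(2m+1)^{16(k+1)^2}.$$

We sort and collect terms after every operation, which does not increase the norm. Different expressions may represent the same element of the algebra. This causes no difficulty, as we never test expressions for equality.

**Lemma 3.** *Consider a polygon with $r$ darts whose labels form a clique $X$. Its weight is represented by an expression over $X$ with integer coefficients and norm at most $2^r$, computable in time $M^{O(1)}$. Each product in this expression has $r$ brackets, and the number of occurrences of vectors of a vertex $v$ in it is twice the number of darts of the polygon labeled $v$.*

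*Proof.* Following the polygon, we write its weight as $\operatorname{tr}(Q_1\cdots Q_r)$. Here $Q_a$ is $P_v$ or its transpose, where $v$ is the label of the $a$-th dart. In both cases $Q_a(i,j)$ is a sum of two terms $\pm p_iq_j$, where $p$ and $q$ are vectors of $v$ of equal parity.

Choose one term, with vectors $p^a,q^a$, for each $a$. Up to the signs of the chosen terms, this choice contributes

$$\sum_{i_1,\dots,i_r}p^1_{i_1}q^1_{i_2}\,p^2_{i_2}q^2_{i_3}\cdots p^r_{i_r}q^r_{i_1}
=\pm\langle q^1,p^2\rangle\cdots\langle q^{r-1},p^r\rangle\langle q^r,p^1\rangle .$$

The sign comes from moving $p^1_{i_1}$ to the end, and it is negative exactly when $p^1$ is odd. There are $2^r$ choices, which proves all claims except the time bound.

For the time bound we let $a$ run from $1$ to $r$. For each choice of terms at the first and the $a$-th dart, we keep the signed sum of the partial products $\langle q^1,p^2\rangle\cdots\langle q^{a-1},p^a\rangle$. These are at most four expressions with at most $M$ terms each. They determine the expressions for $a+1$, and for $a=r$ they determine the trace. □

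**Lemma 4.** *Let $Z$ be an expression over a clique $X$ with integer coefficients, and let $v\in X$. Expressions over $X$ with integer coefficients for $\Theta_vZ$ and $\Delta_vZ$ can be computed with $M^{O(1)}$ arithmetic operations. In both cases the norm grows by a factor of at most $16m^2N$. The operator $\Theta_v$ only rescales products. The operator $\Delta_v$ replaces each product by products with two fewer occurrences of vectors of $v$ and with the same occurrences of all other vectors.*

*Proof.* The operator $\Theta_v$ multiplies a product by the number of occurrences of $\xi_v$ in it, which is at most $4m$.

For $\Delta_v$, write a product of $r$ brackets as a sum, over $r$ indices, of a word of $2r$ variables. Let $(p,q)$ be $(x_v,\bar x_v)$ or $(\xi_v,\bar\xi_v)$. By the Leibniz rule, $\sum_i\partial_{q_i}\partial_{p_i}$ produces one term for each choice of an occurrence of $p$ and an occurrence of $q$. In this term the two variables are deleted and their indices are identified. The sign depends only on the chosen positions and on the parities of the vectors in the word. There are two cases.

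(i) The two occurrences lie in the same bracket. Then its index no longer appears, and summing over it replaces the bracket by $N$.

(ii) They lie in two different brackets, whose other vectors are $a$ and $b$. These now carry the same index. Moving them next to each other and summing replaces the two brackets by $\pm\langle a,b\rangle$.

In both cases we obtain an explicit multiple of a product of $r-1$ brackets. There are at most $(2r)^2\le16m^2$ terms in total, and each has a coefficient of absolute value at most $N$. □

Note that $N$ enters this computation only as a coefficient, in case (i).

### 2.4 Eliminating Vertices

**Proposition 1.** *The following can be computed in time $M^{O(1)}$:*

1. *the polynomial $F_D$ of a given local diagram $D$;*
2. *the polynomial $\sum_{S_0\subseteq S\subseteq S_1}F_{D_S}$ for given sets $S_0\subseteq S_1\subseteq E$.*

*Proof.* By interpolation it suffices to evaluate the polynomial at $N=1,\dots,2m+1$. Fix such an $N$.

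We maintain a list of *factors*. A factor is an even expression over a specified clique, its *scope*. For each vertex $v$, all products of a factor will have the same number of occurrences of vectors of $v$.

For the first statement we start with the weights of the polygons, as given by Lemma 3. Their product is $W_D$. For the second statement we start with one factor for each edge $e$:

- the weight of its twisted polygon if $e\in S_0$;
- the weight of its untwisted polygon if $e\notin S_1$;
- the sum of these two weights otherwise.

The product is then $\sum_{S_0\subseteq S\subseteq S_1}W_{D_S}$, and the operators $L_v$ do not depend on $S$. In both cases Lemma 2 shows that it remains to apply all operators $L_v$ to the product of the list.

We process the vertices in the fixed order, keeping the invariant that scopes contain only unprocessed vertices. When $v$ is reached, every scope containing $v$ is therefore a subset of $B_v$. We multiply the factors with such scopes and obtain an expression $Z$ over $B_v$. Reordering the factors is allowed because they are even. Products never have more than $2m$ brackets, since the initial list has at most $2m$ in total and no operation increases this total.

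The remaining factors contain no variable of $v$, so we may apply $L_v$ to $Z$ alone. By Lemmas 3 and 4, each product of $Z$ has exactly $2|H_v|$ occurrences of vectors of $v$. After one application of $\Theta_v$ and $|H_v|$ applications of $\Delta_v$, none is left. (If $H_v=\emptyset$, no operator is applied.) We replace the multiplied factors by $L_vZ$, which is a factor with scope $B_v\setminus\{v\}$. At the end all factors are numbers, and their product is the desired value.

All expressions have at most $M$ terms, so we use $M^{O(1)}$ arithmetic operations. To bound the size of the numbers, we postpone the constants $-1/(d\cdot d!)$ until the end, so that all coefficients are integers. The norms of the initial factors have upper bounds whose product is at most $8^m$. The norm is submultiplicative, and Lemma 4 is applied at most $4m$ times. Thus all coefficients have absolute value at most $8^m(16m^2N)^{4m}$, and they have polynomially many bits. □

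### 2.5 The Algorithm

To construct an embedding we fix one successor at a time. Doing so at the first remaining vertex keeps the diagram local.

Let $D$ be a nonempty local diagram, let $v$ be the first vertex with $H_v\neq\emptyset$, and let $h_1\in H_v$. Call a dart $h_2\in H_v$ *admissible* if $h_2\ne h_1$ or $H_v=\{h_1\}$. These are exactly the possible values of $\sigma(h_1)$.

**Reduction Rule 1.** *Given an admissible dart $h_2$, delete the sides $h_1^+$ and $h_2^-$. If they form a pair of $\mu$, delete this pair and put $\varepsilon=1$. Otherwise pair their two partners with each other and put $\varepsilon=0$. If $h_1\ne h_2$, replace the two darts by a single dart $h$ with label $v$ and sides $h^-=h_1^-$ and $h^+=h_2^+$. If $h_1=h_2$, delete the dart. Call the resulting diagram $D'$.*

**Lemma 5.** *The diagram $D'$ is local and has one dart fewer than $D$. The rotation systems $\sigma$ of $D$ with $\sigma(h_1)=h_2$ correspond bijectively to the rotation systems $\sigma'$ of $D'$, and $f(D,\sigma)=f(D',\sigma')+\varepsilon$.*

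*Proof.* Only the polygons through $h_1$ and $h_2$ change. The labels of each of them form a clique with first vertex $v$, and so lie in $B_v$. The labels of all new polygons therefore lie in the clique $B_v$, and $D'$ is local.

The bijection replaces the consecutive darts $h_1,h_2$ in the cyclic order at $v$ by $h$, or removes the fixed point $h_1$. The matching $\nu_{\sigma'}$ is then $\nu_\sigma$ without the pair $h_1^+h_2^-$. If $\varepsilon=1$, the cycle through this pair disappears. Otherwise that cycle is shortened. All other cycles are unchanged. □

Given $G$, we proceed as follows.

1. Compute the order of $V$, the supergraph $\widehat G$ and a spanning tree $T$.
2. Compute the two polynomials in (1) by Proposition 1, and output the distributions.
3. To find an embedding in a surface with a positive count, let $f$ be the corresponding number of faces. If the surface is orientable, put $S=\emptyset$. Otherwise decide for the edges outside $T$, one at a time, whether they belong to $S$. Always keep the number of completions $(\sigma,S)$ with $f$ faces and $S\neq\emptyset$ positive.
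4. Put $D=D_S$. While $D$ is nonempty, try all admissible darts in Reduction Rule 1 and choose one for which the coefficient of $t^{f-\varepsilon}$ in $F_{D'}$ is positive. Replace $D$ by $D'$ and $f$ by $f-\varepsilon$.
5. Undo the reductions to obtain $\sigma$, and output $(\sigma,S)$.

**Theorem 2.** *Let $G$ be a connected graph with $m$ edges and treewidth at most $k$. Its genus distribution and its crosscap distribution can be computed in time $(2m)^{O(k^2)}$. Within the same time one can construct a cellular embedding of $G$ in each surface that admits one.*

*In particular, Theorem 1 holds.*

*Proof.* Step 2 is correct by Euler's formula. The counts in Step 3 come from the second part of Proposition 1, where we subtract $F_{D_\emptyset}$ as long as no edge has been put into $S$. The counts for the two possible decisions add up to the current count, so one of them is positive.

By Lemma 5, $F_D$ is the sum of $t^\varepsilon F_{D'}$ over the admissible darts. Hence Step 4 always finds a suitable dart. Its diagrams are local, so the first part of Proposition 1 applies to them. It ends after $2m$ rounds with the empty diagram and $f=0$. By Lemma 5, Step 5 then produces an embedding with the required number of faces.

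There are $O(m)$ surfaces to consider, and each requires $O(m^2)$ applications of Proposition 1. Step 1 takes time $n^{O(k)}$, and $n\le m+1$. The time bound follows from the bound on $M$. □

The algorithm also improves on exhaustive search for dense graphs, which can have $2^{\Theta(n^2\log n)}$ rotation systems.

**Corollary 1.** *The genus distribution and the crosscap distribution of a connected simple graph with $n$ vertices can be computed in time $2^{O(n^2)}$.*

*Proof.* Take any order, let $\widehat G$ be complete, and put $k=n-1$. Then $M\le2^{2m+s}\le2^{17n^2}$, and Proposition 1 applies. □

## 3 W[1]-Hardness

We now show that the degree of the polynomial in Theorem 2 must grow with $k$ unless FPT = W[1], even if only the genus is required.

**Theorem 3.** GENUS *is W[1]-hard on simple bipartite graphs when parameterized by the size of a given vertex set whose deletion leaves a disjoint union of paths. Hence it is W[1]-hard for each of the parameters treewidth, pathwidth and feedback vertex number.*

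The reduction passes through a numerical problem.

> ODD VECTOR PARTITION
>
> *Instance:* A family $A$ of nonzero vectors in $\mathbb Z_{\ge0}^d$, written in unary, whose sum is $2\tau$ for a vector $\tau$ with odd entries.
>
> *Parameter:* The dimension $d$.
>
> *Question:* Does some subfamily of $A$ have sum $\tau$?

Unary multidimensional subset sum is known to be W[1]-hard [9]. We include a short derivation of the variant that we need.

**Lemma 6.** ODD VECTOR PARTITION *is W[1]-hard.*

*Proof.* We use Theorem 3 of [13], which concerns the following problem. We are given a simple bipartite graph with parts $U$ and $W$, and for each vertex a list $K(\cdot)$ of integers between $0$ and its degree. Each $u\in U$ has a list $\{0,r_u\}$ with $1\le r_u\le|W|$. The question is whether some spanning subgraph gives every vertex a degree from its list. The theorem states that this is W[1]-hard for the parameter $|W|$.

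Group the vertices of $U$ into modules, where a module is a maximal set of vertices with the same neighborhood and the same list. There are at most $|W|2^{|W|}$ modules. We use one coordinate for each module and two coordinates $w,w'$ for each $w\in W$. We create the following vectors, whose unspecified entries are $0$.

- For each $u\in U$ and each set $Y$ of neighbors of $u$ with $|Y|\in K(u)$, a vector with entry $1$ at the module of $u$ and at every $w\in Y$.
- For each $w\in W$ and $c\in K(w)$, a vector with entry $1$ at $w'$ and entry $|U|-c$ at $w$.

Let $\theta$ have entry $|C|$ at each module $C$, entry $|U|$ at each $w$, and entry $1$ at each $w'$.

A subfamily with sum $\theta$ selects $|C|$ sets $Y$ for each module $C$. These can be assigned bijectively to the vertices of $C$, since those vertices are interchangeable. The subfamily also selects one $c\in K(w)$ for each $w$, and exactly $c$ selected sets contain $w$. This gives the required subgraph. Conversely, such a subgraph gives a subfamily with sum $\theta$.

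Let $\Sigma$ be the sum of all vectors created, and let $\mathbf 1$ be the all-ones vector. The family $A$ consists of the doubles of these vectors and the two further vectors $2\Sigma+\mathbf 1$ and $4\theta+\mathbf 1$. Then $\tau=2\Sigma+2\theta+\mathbf 1$ has odd entries. The two further vectors add up to more than $\tau$, so a partition into two parts of sum $\tau$ separates them. Such a partition therefore exists exactly when some of the doubled vectors have sum $\tau-(2\Sigma+\mathbf 1)=2\theta$.

The dimension is bounded by a function of $|W|$. The construction takes time $2^{O(|W|)}$ times a polynomial, also with unary output. □

From now on graphs are simple and no edge is twisted. We write the rotation at a vertex as a cyclic order of its neighbors. A facial walk that enters $v$ from $u$ continues to the successor of $u$ in the rotation at $v$. A rotation system is *quadrangular* if every facial walk is a 4-cycle.

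Our graph will have a few special vertices, the *hubs*, one of which is called $b$. Let $h_0h_1\cdots h_\ell$, with $\ell\ge3$, be a word of hubs other than $b$ in which any three consecutive letters are distinct. The *strip* of this word is a path

$$p_1\,q_1\,p_2\,q_2\cdots q_{\ell-1}\,p_\ell$$

of new vertices, where each $p_j$ is also joined to $b$, $h_{j-1}$ and $h_j$. The vertices of the path have no other neighbors. The *standard rotation* at $p_j$ is

$$(b,\ q_{j-1},\ h_{j-1},\ h_j,\ q_j),$$

where $q_0$ and $q_\ell$ are omitted.

**Lemma 7.** *In a quadrangular rotation system, either all vertices $p_2,\dots,p_{\ell-1}$ of a strip have the standard rotation, or all have its reverse.*

*Proof.* Let $1\le j<\ell$. There are facial cycles $(p_j,q_j,p_{j+1},w)$ and $(p_{j+1},q_j,p_j,w')$. Both $w$ and $w'$ are common neighbors of $p_j$ and $p_{j+1}$ other than $q_j$. Since $h_{j-1}\ne h_{j+1}$, they belong to $\{b,h_j\}$.

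The rotation at $p_j$ contains $w,q_j,w'$ consecutively, and the rotation at $p_{j+1}$ contains $w',q_j,w$ consecutively. As $p_j$ has more than two neighbors, $w\ne w'$. Call $q_j$ *positive* if $w=h_j$ and $w'=b$, and *negative* otherwise.

Now let $1<j<\ell$. If $q_{j-1}$ were positive and $q_j$ negative, both would be the successor of $b$ at $p_j$. If $q_{j-1}$ were negative and $q_j$ positive, both would be its predecessor. So all $q_j$ have the same sign.

If they are positive, the rotation at $p_j$ contains the consecutive triples $b,q_{j-1},h_{j-1}$ and $h_j,q_j,b$, and hence is standard. If they are negative, both triples are reversed. □

We call the strip *positive* or *negative* accordingly.

Let $A$ be an instance of ODD VECTOR PARTITION. We first duplicate every coordinate, so that there are $2d$ coordinates and $a_{2i-1}=a_{2i}$ for all $a\in A$ and $i\in[d]$. This does not change the answer. The hubs are $b$, $o$, and $x_i,y_i,z_i$ for $i\in[2d]$.

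For each $a\in A$, form an index sequence by writing the pair $2i-1,2i$ exactly $a_{2i}$ times, for $i=1,\dots,d$ in turn. Each index $i\in[2d]$ occurs $a_i$ times, and consecutive indices differ. The word of $a$ starts with $o$ and continues with the five letters

$$x_i\ y_i\ z_i\ x_i\ o$$

for each index $i$ of the sequence. Any three consecutive letters are distinct. The graph $G_A$ consists of the hubs and the strips of these words.

Each occurrence of an index $i$ gives five consecutive vertices $p_j$, which we call a *unit* of type $i$. There are $2\tau_i$ units of type $i$.

Deleting the $6d+2$ hubs from $G_A$ leaves disjoint paths. The graph is connected and simple, and it has minimum degree at least $2$. It is bipartite, with the vertices $p_j$ of all strips forming one part.

**Lemma 8.** *The graph $G_A$ has a quadrangular rotation system if and only if some subfamily of $A$ has sum $\tau$.*

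*Proof.* Suppose that we have a quadrangular rotation system, and fix $i\in[2d]$. The common neighbors of $y_i$ and $z_i$ are the middle vertices of the units of type $i$. By Lemma 7, a facial walk passes such a vertex from $y_i$ to $z_i$ exactly when its strip is positive, and from $z_i$ to $y_i$ exactly when its strip is negative. A face containing either kind of passage has the form $(y_i,p,z_i,p')$, and so it contains one of each kind.

Hence the positive strips contain exactly half of the units of type $i$. This holds for every $i$, so the vectors of the positive strips have sum $\tau$.

Conversely, let $A'\subseteq A$ have sum $\tau$. For each $a\notin A'$, reverse its word and renumber its strip from the other end. This does not change the graph. For each $i$ there are now $\tau_i$ *forward* units, which read $o\,x_i\,y_i\,z_i\,x_i\,o$, and $\tau_i$ *backward* units, which read $o\,x_i\,z_i\,y_i\,x_i\,o$. We denote them by $\alpha_t$ and $\beta_t$ respectively, where $t$ is taken modulo $\tau_i$ and the type is suppressed. The five vertices of a unit $\gamma$ are $\gamma^1,\dots,\gamma^5$, in order.

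Arrange the strips in a cyclic order and take the following directed 4-cycles.

(a) For each vertex $q_j$, the cycles $(h_j,p_j,q_j,p_{j+1})$ and $(b,p_{j+1},q_j,p_j)$.

(b) For each strip, the cycle $(o,p,b,p')$, where $p$ is its last vertex and $p'$ is the first vertex of the next strip.

(c) For each unit $\gamma$ of type $i$, the cycle $(o,\gamma^1,x_i,\gamma^5)$.

(d) For each $i$ and $t$, the cycles

$$(x_i,\alpha_t^2,y_i,\beta_t^4),\qquad (y_i,\alpha_t^3,z_i,\beta_{t+1}^3),\qquad (z_i,\alpha_t^4,x_i,\beta_{t+2}^2).$$

At each $p_j$, these cycles use every pair of successive neighbors in the standard rotation exactly once, and they use no other pair. Indeed, (a) uses the pairs that involve $q_{j-1}$ or $q_j$, and (b) uses the pairs formed by $b$ and $o$ at the ends of a strip. The pair $h_{j-1},h_j$ is used by (c) or (d).

Every edge has exactly one end of the form $p_j$, so every edge is traversed once in each direction. At each vertex $v$, the passages $u,v,u'$ therefore define a permutation $u\mapsto u'$ of its neighbors. It remains to check that each of these permutations is a single cycle. This is clear at the vertices $p_j$ and $q_j$. At the hubs we have the following.

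- At $b$ we have $p_j\mapsto p_{j+1}$ along each strip, and the last vertex of a strip is mapped to the first vertex of the next strip.
- At $o$ we have $\gamma^5\mapsto\gamma^1$ for each unit $\gamma$. The vertex $\gamma^1$ is mapped to the fifth vertex of the preceding unit, in the cyclic order of all units.
- At $y_i$ we have $\alpha_t^3\mapsto\alpha_t^2\mapsto\beta_t^4\mapsto\beta_t^3\mapsto\alpha_{t-1}^3$.
- At $z_i$ we have $\alpha_t^4\mapsto\alpha_t^3\mapsto\beta_{t+1}^3\mapsto\beta_{t+1}^2\mapsto\alpha_{t-1}^4$.
- At $x_i$ we have $\gamma^2\mapsto\gamma^1\mapsto\gamma^5\mapsto\gamma^4$ for each unit $\gamma$ of type $i$. In addition, $\alpha_t^4\mapsto\beta_{t+2}^2$ and $\beta_{t+2}^4\mapsto\alpha_{t+2}^2$.

The first four permutations are single cycles. So is the last, because $\tau_i$ is odd and steps of $2$ run through all residues modulo $\tau_i$. We have thus obtained a rotation system whose faces are the 4-cycles (a)–(d). □

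Let $G_A$ have $n$ vertices and $m$ edges. Since it is simple and has minimum degree at least $2$, no facial walk returns along the edge it has just used. Since it is bipartite, every facial walk has length at least $4$, with equality only for a 4-cycle. An embedding therefore has at most $m/2$ faces, and its genus is at least

$$g_0=1-\frac n2+\frac m4,$$

with equality exactly when the rotation system is quadrangular.

The total number of units is $R=2\sum_{i=1}^{2d}\tau_i$, which is a multiple of $4$ and at least $4d$. We have $n=10R-|A|+6d+2$ and $m=25R-2|A|$. Hence $g_0=5R/4-3d$ is a nonnegative integer.

By Lemma 8, the genus of $G_A$ is at most $g_0$ if and only if $A$ is a yes-instance. The construction takes polynomial time because $A$ is written in unary, and the new parameter is $6d+2$. Together with Lemma 6, this proves Theorem 3.

## 4 Conclusion

For every fixed treewidth, the embeddings of a graph in every surface can be counted in polynomial time, and an embedding of minimum genus can be found in polynomial time. No bound on the degrees is needed. For the orientable genus this cannot be improved to fixed-parameter tractability unless FPT = W[1].

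We do not know whether the exponent $O(k^2)$ can be lowered to $O(k)$. Our strips are long paths, so the reduction does not settle the parameters treedepth and vertex cover number. It also depends on orientability, since a twisted edge allows two strips of the same sign to share a face. It would be interesting to know whether the crosscap distribution is nevertheless W[1]-hard to compute for the parameter treewidth.
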